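\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{theo}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\so}{\mathfrak{so}(n)}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\fin}{\hfill$\square$\medskip}

\title{On Makeev's conjecture for bodies of constant width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\textbf{Abstract}}

\smallskip

{\small A universal cover is a subset of $\R^n$ which contains a congruent copy of every set of diameter one. Makeev conjectured that the intersection of the $n(n+1)/2$ centered slabs of unit width orthogonal to the edges of a regular simplex is a universal cover. This is known to be true for $n=2$ and $n=3$. We prove that it is false in every dimension $n\geq 4$: there are real analytic bodies of constant width one, arbitrarily close to a ball, which fit in no position of this polytope.}

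\medskip

\centerline{\small\em 2020 MSC: 52A20, 52C17, 55M20}

\section*{Introduction}

A set $P\subset\R^n$ is a \emph{universal cover} if every set of diameter one is contained in a congruent copy of $P$. Since such a set always lies in a convex body of constant width one, it is enough to cover these bodies. P\'al \cite{Pa} proved in 1920 that the regular hexagon of width one is a universal cover of the plane. His theorem solves the planar case of Borsuk's problem and is the starting point of the work on Lebesgue's covering problem.

The hexagon has a natural analogue in every dimension. Let $A_n\subset\Sp$ be the set of the $n(n+1)$ oriented edges of a regular simplex with unit edge length, and put
$$P_n:=\{x\in\R^n \ | \ \<x,r\>\leq 1/2 \ \mbox{ for all } r\in A_n\}.$$
\emph{Makeev's conjecture} \cite{M1}, which dates from 1994, asserts that $P_n$ is a universal cover. Equivalently, every body of constant width one should be inscribed in a congruent copy of $P_n$. This amounts to $n(n+1)/2$ equations, which is exactly the dimension of the group of rigid motions.

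\medskip

The polytope $P_3$ is the rhombic dodecahedron, and in this case the conjecture was proved independently by Makeev \cite{M2}, by Hausel, Makai and Sz\H{u}cs \cite{HMS} and by Kuperberg \cite{Ku}. The reason is that a generic body has an odd number of circumscribed copies of $P_3$. Kuperberg also showed that the corresponding homological count is zero for $n\geq4$. As he pointed out, this leaves the geometric question undecided: a body is described by one function of $n-1$ variables, so the maps on the rotation group which come from bodies are very special. To our knowledge no case with $n\geq4$ has been settled. The related conjecture of Knaster was disproved in high dimensions by Kashin and Szarek \cite{KS}, but their examples are norms, hence even functions, whereas the present problem concerns odd ones. The lower bound of \cite{ABPR} for the volume of a universal cover is far below the volume of $P_n$.

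\medskip

In this paper we settle all the remaining dimensions.

\bigskip

\noindent\textbf{Main Theorem:} {\em Let $n\geq4$. There is an odd polynomial $h$ on $\R^n$ such that, for all small $\epsilon>0$, the function $\frac12+\epsilon h$ on $\Sp$ is the support function of a body of constant width one which is contained in no congruent copy of $P_n$.}

\bigskip

Together with the results quoted above, this gives:

\bigskip

\noindent\textbf{Corollary:} {\em The polytope $P_n$, $n\geq2$, is a universal cover if and only if $n=2$ or $n=3$.}

\bigskip

We prove more generally that, for a large class of symmetric polytopes with $n(n+1)$ facets circumscribed about the ball of diameter one, a single parity decides whether the polytope is a universal cover when $n\geq4$ (Theorem \ref{crit}). In particular, almost none of them is. On the other hand, the number of facets predicted by Makeev is attained in every dimension by a different polytope (Proposition \ref{other}). Our construction is not explicit, and gives no bound on the degree of $h$.

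\medskip

We use the same decomposition as Anciaux and Guilfoyle \cite{AG} do for the Blaschke-Lebesgue problem. They write the support function of a body of constant width $2w$ as $w+h$ with $h$ odd. Passing to parallel bodies changes $w$ and leaves $h$ alone, so the problem becomes one about $h$. They then test an extremal $h$ against odd deformations supported in a small set $U\cup(-U)$. For the covering problem the reduction to odd functions is already in \cite{HMS} and \cite{Ku}. Since $w$ can be increased at no cost, deformations of any size are allowed. We choose $h$ with the least number of circumscribed copies of the polytope. If there are two of them, we join them by a path of rotations and deform $h$ in thin tubes around the curves which the facet normals describe on the sphere, until the two copies cancel. The main point is that no other copy appears. A normal which enters a tube is released from one equation, but it has to satisfy $n-2$ conditions to get there, and $n-2>1$ exactly when $n\geq4$.

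Cancelling two zeros along an arc is a classical device of differential topology, in the spirit of Whitney \cite{Wh}. Changing one component of a map at a time is borrowed from the removal of singularities of Gromov and Eliashberg \cite{GE}.

\section{Constant width bodies in a polytope}

Throughout the paper $d:=n(n-1)/2=\dim O(n)$, and ``smooth'' means $C^\infty$. A \emph{system} is a set $R=-R\subset\Sp$ which spans $\R^n$ and consists of $n+d$ antipodal pairs. Its polytope and its symmetry group are
$$P(R):=\{x \ | \ \<x,r\>\leq1/2 \mbox{ for all } r\in R\},\qquad G:=\{g\in O(n) \ | \ gR=R\}.$$

A convex body has constant width $2w$ if and only if its support function is $w+h$ with $h$ odd. Conversely, if $h$ is smooth and odd, then $w+h$ is a support function for all large $w$, because ${\rm Hess}(h)+(h+w){\rm Id}$ is then positive definite.

\begin{prop}\label{odd}
Let $Q\in O(n)$. The body with support function $w+h$, where $h$ is odd, lies in a translate of $2w\,QP(R)$ if and only if $h$ agrees on $QR$ with a linear function.
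\end{prop}

\pf The body lies in $x+2w\,QP(R)$ if and only if $h(u)\leq\<x,u\>$ for all $u\in QR$. Both sides are odd in $u$, so these inequalities are equalities. \fin

Let $W$ be the space of odd functions on $R$ modulo linear functions, and let $F^h(Q)\in W$ be the class of $r\mapsto h(Qr)$. To write it in coordinates, choose a basis $b_1,\dots,b_n$ of $\R^n$ in $R$, and representatives $r_k=\sum_ic_{ki}b_i$, $1\leq k\leq d$, of the other pairs. Then $F=F^h:O(n)\to W\simeq\R^d$ has components
\begin{equation}\label{F}
F_k(Q)=h(Qr_k)-\sum_{i=1}^nc_{ki}\,h(Qb_i).
\end{equation}
By Proposition \ref{odd}, $P(R)$ is a universal cover if $F^h$ has a zero for every continuous odd $h$, and it is not if $F^h$ has no zero for some smooth odd $h$.

The group $G$ acts linearly on $W$, and $F(Qg)=g^{-1}F(Q)$. Thus $F$ is a section of a vector bundle of rank $d$ over the closed $d$-manifold $O(n)/G$. We call a smooth odd function $h$ \emph{regular} if $0$ is a regular value of $F^h$, and we then denote by $N(h)$ the number of zeros in $O(n)/G$. Regularity and the number $N(h)$ are stable under $C^1$-small perturbations.

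Let ${\cal P}$ be the space of homogeneous polynomials of degree $2(n+d)-1$. Its elements take arbitrary values at any $n+d$ pairwise non-parallel unit vectors $u_i$, as the products $\<u,u_i\>\prod_{j\neq i}(|u|^2-\<u,u_j\>^2)$ show. Hence $(q,Q)\mapsto F^{h+q}(Q)$ is a submersion, and by Sard's theorem $h+q$ is regular for almost every $q\in{\cal P}$.

We identify the tangent spaces of $O(n)$ with $\so$ by left translation, and fix an orientation of $\so$. The \emph{index} of a nondegenerate zero is the sign of $\det dF$. For regular $h$, the indices add up to zero on each component of $O(n)$, since a map from a closed oriented $d$-manifold to $\R^d$ has degree zero.

Finally, the parity of the number of zeros of a transverse section in a component of $O(n)/G$ does not depend on the section. If there are two components, the two parities agree, as one sees by composing $h$ with a reflection. We denote this parity by $e(R)\in\{0,1\}$.

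\begin{theo}\label{parity}
Let $n\geq4$. If $R=A_n$, or if $G=\{\pm {\rm Id}\}$, then $e(R)=0$.
\end{theo}

The case of $A_n$ is due to Kuperberg \cite{Ku}. We include a proof in Section~\ref{secparity}.

\section{Removing circumscribed polytopes}

We say that a system $R$ is \emph{admissible} if
\begin{itemize}
\item[(A)] every linear subspace of dimension $\rho$ contains at most $\rho(\rho+1)/2$ pairs of $R$;
\item[(B)] if $Q\in O(n)$ and $R\cap QR$ spans $\R^n$, then $Q\in G$.
\end{itemize}

\begin{lemm}\label{adm}
Let $n\geq4$. The system $A_n$ is admissible. Almost every system is admissible and has $G=\{\pm{\rm Id}\}$.
\end{lemm}

\pf View a symmetric subset of $A_n$ as a graph on the vertices of the simplex. The edges lying in a subspace of dimension $\rho$ form disjoint complete graphs on $m_1,m_2,\dots$ vertices, with $\sum(m_i-1)\leq\rho$. This gives (A). If two elements of $A_n$ have inner product $-1/2$, their sum belongs to $A_n$, and the same holds in $QA_n$. Hence $A_n\cap QA_n$ is also a disjoint union of complete graphs. If it spans $\R^n$ it is connected, so it is all of $A_n$. This gives (B).

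For almost every system, any $n$ of its lines are independent, and the angles between its lines are distinct and different from $\pi/2$. Then (A) is clear. An orthogonal map sending $n$ of these lines to lines of the system preserves each pair of them, hence each of them. As they are not orthogonal, the map is $\pm{\rm Id}$. \fin

The following theorem is the core of the paper. Its proof occupies Sections \ref{secpath} to \ref{seccancel}.

\begin{theo}\label{cancel}
Let $n\geq4$, let $R$ be admissible and let $h$ be regular. Suppose that $F^h$ has two zeros $Q_0$ and $Q_1\notin Q_0G$ of opposite indices in the same component of $O(n)$. Then there is a regular function $\tilde h$ with $N(\tilde h)=N(h)-2$.
\end{theo}

\begin{theo}\label{crit}
Let $n\geq4$ and let $R$ be admissible. Then $P(R)$ is a universal cover if and only if $e(R)=1$. If $e(R)=0$, there is a smooth odd function $h$ such that $F^h$ has no zero.
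\end{theo}

\pf If $F^h$ has no zero for some continuous odd $h$, the same is true for nearby smooth odd functions, and so $e(R)=0$. Hence $P(R)$ is a universal cover when $e(R)=1$.

Now let $e(R)=0$, and take a regular $h$ which minimizes $N$. Suppose that some component of $O(n)$ contains a zero. Then it contains zeros of both indices. These zeros do not all belong to one $G$-orbit, because $e(R)=0$. Therefore some positive zero and some negative zero belong to different orbits, and Theorem \ref{cancel} contradicts the minimality of $N(h)$. \fin

\section{Proof of the main theorem}

Take $R=A_n$ with $n\geq4$. By Theorem \ref{parity}, Lemma \ref{adm} and Theorem \ref{crit}, there is a smooth odd $h$ such that $F^h$ does not vanish on $O(n)$. By compactness this property survives a uniformly small perturbation, so we may take $h$ to be an odd polynomial. For small $\epsilon>0$, the function $\frac12+\epsilon h$ is the support function of a body of constant width one, with real analytic boundary of positive curvature. Since $F^{\epsilon h}=\epsilon F^h$ has no zero, Proposition \ref{odd} shows that this body lies in no congruent copy of $P_n$. This proves the main theorem.

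\medskip

The same three results show that $P(R)$ fails to be a universal cover for almost every system $R$. The next proposition shows that there are exceptions in every dimension. It is a direct application of the Borsuk-Ulam theorem for Stiefel manifolds in the form given in \cite{CCFH}, whose short proof we repeat.

\begin{prop}\label{other}
Let $n\geq2$, let $e_1,\dots,e_n$ be the standard basis, and let $R$ consist of the vectors $(\pm e_i\pm e_j)/\sqrt2$ with $i\neq j$ and $i+j>n$, together with the vectors $\pm e_i$ with $2i>n$. Then $P(R)$ has $n(n+1)$ facets and is a universal cover.
\end{prop}

\pf The set $R$ has as many antipodal pairs as there are ordered pairs $(i,j)$ with $i+j>n$, namely $n(n+1)/2$. Let $h$ be continuous and odd. For $Q\in O(n)$ with columns $q_1,\dots,q_n$, put $x_{ii}:=h(q_i)$ and
$$x_{ij}:=\frac1{\sqrt2}\left(h\Big(\frac{q_i+q_j}{\sqrt2}\Big)+h\Big(\frac{q_i-q_j}{\sqrt2}\Big)\right),\qquad j\neq i.$$
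If for each $i$ the $i$ numbers $x_{ij}$, $j>n-i$, have a common value $x_i$, then $h$ agrees on $QR$ with $\<\sum x_iq_i,\cdot\>$. We therefore need a zero of a map $O(n)\to\R^0\oplus\R^1\oplus\dots\oplus\R^{n-1}$ whose $i$-th block is odd in $q_i$ and even in the other columns. Such maps are the sections of a bundle of rank $d$ over $O(n)/\{\pm1\}^n$. The section whose $i$-th block consists of the first $i-1$ coordinates of $q_i$ vanishes only at the class of the identity, and it is transverse there. Hence every continuous section has a zero. \fin

\section{Deformations along a path}\label{secpath}

In Sections \ref{secpath} to \ref{seccancel} we assume that $n\geq4$ and that $R$ is admissible. The \emph{rank} of a set of vectors is the dimension of its span. The pointwise stabilizer of a set of rank $\rho$ has codimension
$$\nu(\rho):=\rho(2n-\rho-1)/2$$
in $O(n)$. We have $\nu(n-1)=\nu(n)=d$, and
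\begin{equation}\label{excess}
\nu(\rho)-1-\frac{\rho(\rho+1)}2=\rho(n-1-\rho)-1\geq n-3>0\qquad\mbox{for } 1\leq\rho\leq n-2.
\end{equation}
Each plane spanned by two elements $r,r'$ of $R$ defines a hyperplane $\{\omega \ | \ \<\omega r,r'\>=0\}$ of $\so$, which we call a \emph{wall}. Distinct planes define distinct walls. If $\omega$ lies on at most one wall, then $\omega r\neq0$ for all $r\in R$, because $r$ belongs to at least two of these planes.

Let $I:=[-3,3]$. For a smooth path $\gamma:I\to O(n)$ we write
$$\omega(t):=\gamma(t)^{-1}\gamma'(t),\qquad C_r:=\gamma(I)r,\qquad C:=\bigcup_{r\in R}C_r.$$
We call $\gamma$ \emph{generic} if it has the following three properties.
\begin{itemize}
\item[(G1)] Each $\omega(t)$ lies on at most one wall, and on none except for finitely many $t$.
\item[(G2)] The map $(t,r)\mapsto\gamma(t)r$ is injective on $I\times R$.
\item[(G3)] Let $S_1,\dots,S_\ell$ be disjoint nonempty symmetric subsets of $R$, of ranks $\rho_1,\dots,\rho_\ell$. The set of those $Q\in O(n)$ for which there are distinct $t_1,\dots,t_\ell$ with $QS_i\subset\gamma(t_i)R$ for all $i$ is covered by finitely many smooth images of manifolds of dimension
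\begin{equation}\label{dim}
d-\sum_{i=1}^\ell(\nu(\rho_i)-1).
\end{equation}
In particular it is empty if this number is negative.
\end{itemize}
For a generic path, the $C_r$ are disjoint embedded arcs.

\begin{lemm}\label{generic}
Every smooth path is a $C^\infty$ limit of generic paths.
\end{lemm}

\pf Extend the path to an open interval and consider $\gamma_p(t):=\gamma(t)\exp p(t)$, where $p$ is a small $\so$-valued polynomial of degree at most $n+d$. By varying $p$ we can move independently the values of $\gamma_p$ at up to $n+d$ distinct times. We can also move freely its velocity at any one time. We apply the parametric transversality theorem three times.

First, for almost every $p$ the velocity is transverse to the walls and misses their pairwise intersections, which gives (G1). Second, for $t\neq t'$ the equation $\gamma_p(t)r=\gamma_p(t')r'$ has codimension $n-1>2$, which gives (G2). Third, the inclusion $QS_i\subset\gamma_p(t_i)R$ says that $\gamma_p(t_i)^{-1}Q$ lies in one of finitely many cosets of the pointwise stabilizer of $S_i$. This is a condition of codimension $\nu(\rho_i)$. For almost every $p$, the solutions $(Q,t_1,\dots,t_\ell)$ thus form finitely many manifolds of dimension (\ref{dim}), which gives (G3). \fin

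Fix a generic path $\gamma$ and an element $a\in R$. We call $Q\in O(n)$ an \emph{$a$-solution} of $h$ if $QR$ meets $C_a$ and $h$ agrees with a linear function on $QR\setminus(C_a\cup C_{-a})$. These are the positions near which a deformation of $h$ along $C_a$ could create a zero.

\begin{lemm}\label{key}
Let $h$ be smooth and odd.

{\rm(a)} By an arbitrarily $C^1$-small smooth odd perturbation, which does not change $h$ or $dh$ on $C$, one can arrange that all $a$-solutions lie in $\gamma(I)G$.

{\rm(b)} Let $Q_0\in O(n)$. By an arbitrarily $C^1$-small smooth odd perturbation, which does not change $h$ or $dh$ on $Q_0R$, one can arrange that every zero $Q\notin Q_0G$ satisfies $QR\cap Q_0R=\emptyset$.
\end{lemm}

\pf (a) Let $\phi\geq0$ be a smooth even function whose zero set is $C$, and put $h_q:=h+\phi q$ for $q\in{\cal P}$. We show that almost every $q$ works.

Let $Q\notin\gamma(I)G$ be such that $QR$ meets $C_a$. By (G2) there are only finitely many times $t_1,\dots,t_\ell$ at which $\gamma(t)R$ meets $QR$, and the sets $S_i:=R\cap Q^{-1}\gamma(t_i)R$ are disjoint. By (B) their ranks $\rho_i$ are at most $n-1$. Let $m_i$ be the number of pairs in $S_i$, and put
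$$S:=\bigcup_i S_i,\qquad m:=\sum_i m_i,\qquad T:=\{r\in S \ | \ Qr\notin C_a\cup C_{-a}\}.$$
Let $\tau$ be the rank of $T$. There are finitely many possibilities for $(S_1,\dots,S_\ell,T)$, so we may fix one of them.

Choose a basis of the span of $T$ inside $T$. Complete it to a basis of the span of $T\cup(R\setminus S)$ by at most $n-\tau$ elements of $R\setminus S$. At least
$$(n+d-m)-(n-\tau)=d-m+\tau$$
pairs of $R\setminus S$ are not used. If $Q$ is an $a$-solution of $h_q$, each unused pair $\pm r$ yields an equation, expressing $h_q(Qr)$ as a fixed linear combination of the values of $h_q\circ Q$ on the basis. These equations are smooth in $(Q,q)$. On the open set where $Q(R\setminus S)$ misses $C$ they are submersive in $q$, because each $h_q(Qr)$ with $r\notin S$ can be changed without changing the values on the other pairs of $QR$.

Pull the equations back to the manifolds given by (G3). By Sard's theorem they have no solution for almost every $q$, provided that their number exceeds (\ref{dim}). It therefore suffices to check that
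\begin{equation}\label{count}
\tau+\sum_{i=1}^\ell\big(\nu(\rho_i)-1-m_i\big)>0.
\end{equation}
If all $\rho_i\leq n-2$, this follows from (A) and (\ref{excess}). Otherwise, say $\rho_1=n-1$, so that $\nu(\rho_1)=d$. The number (\ref{dim}) is nonnegative and each $\nu(\rho_i)-1$ is at least $n-2\geq2$, which forces $\ell=1$. By (G2), $S\setminus T$ is then a single pair, so $\tau\geq n-2$. By (A) we have $m_1\leq d$. The left side of (\ref{count}) is thus at least $n-3>0$.

\smallskip

(b) Argue in the same way, with $Q_0R$ in place of $C$ and $S=T=R\cap Q^{-1}Q_0R$. If this set is nonempty, has rank $\rho$ and contains $m$ pairs, then $1\leq\rho\leq n-1$ by (B), and $m\leq\nu(\rho)$ by (A). The matrix $Q$ lies in a finite union of cosets of dimension $d-\nu(\rho)$, while the number of equations is at least $d-m+\rho>d-\nu(\rho)$. \fin

\begin{lemm}\label{tube}
Suppose that all $a$-solutions of $h$ lie in $\gamma(I)G$, and let $U$ be an open neighborhood of $\gamma(I)$. Then $C_a\cup C_{-a}$ has a neighborhood $V$ with the following property. If $\tilde h$ is any odd function equal to $h$ outside $V$, then $F^{\tilde h}$ and $F^h$ have the same zeros outside $UG$, and coincide near these zeros.
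\end{lemm}

\pf Let $V_j$ be the closed $1/j$-neighborhood of $C_a\cup C_{-a}$. We claim that for some $j$ there is no $Q\notin UG$ such that $QR$ meets $V_j$ and $h$ agrees with a linear function on $QR\setminus V_j$. Otherwise, such matrices $Q_j$ have a subsequence converging to some $Q\notin UG$, and $QR$ meets $C_a$. Let $R'$ be the set of $r\in R$ with $Qr\notin C_a\cup C_{-a}$. Far enough along the subsequence, $Q_jR'$ misses $V_j$, so $h\circ Q_j$ agrees on $R'$ with a linear function. The restrictions of linear functions to $R'$ form a closed set. Hence $Q$ is an $a$-solution, a contradiction.

Take $V=V_j$ as in the claim. If $Q\notin UG$ is a zero of either map, then $QR$ misses $V$, and so the two maps coincide near $Q$. \fin

Note that Lemma \ref{tube} puts no restriction on the size of $\tilde h-h$.

\section{The derivatives transverse to the path}

For $\omega\in\so$ lying on at most one wall, and for $1\leq k\leq d-1$, let $E_k(\omega)$ be the space of linear forms
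$$\alpha\mapsto\<\alpha r_k,y\>\quad\mbox{on }\so,\qquad\mbox{where } y\perp r_k \mbox{ and } y\perp\omega r_k.$$
It is a subspace of dimension $n-2$ of $(\so/\R\omega)^*$. By (\ref{F}), it consists of the changes of $dF_k$ at a point of a path with velocity $\omega$ which are obtained by changing the derivative of $h$ in the directions normal to $C_{r_k}$.

We use Rado's theorem \cite{Ra}: given subspaces $E_1,\dots,E_m$ of a vector space, there are linearly independent vectors $\eta_k\in E_k$ if and only if $\dim\sum_{k\in J}E_k\geq|J|$ for all $J\subset\{1,\dots,m\}$.

\begin{lemm}\label{det}
Let $\omega$ lie on at most one wall, let $a_1,\dots,a_{d-1}\in(\so/\R\omega)^*$, and consider the polynomial
$$p(\eta):=\det(a_1+\eta_1,\dots,a_{d-1}+\eta_{d-1}),\qquad \eta_k\in E_k(\omega).$$
Then the set $\{p>0\}$ is nonempty. If $\omega$ lies on no wall, this set is connected.
\end{lemm}

\pf We first show that, for every nonempty $J\subset\{1,\dots,d-1\}$,
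\begin{equation}\label{hall}
\dim\sum_{k\in J}E_k\geq|J|,
\end{equation}
and that the inequality is strict if $J$ is a proper subset and $\omega$ lies on no wall.

Let $\rho$ be the rank of $\{r_k \ | \ k\in J\}$, and select a basis from this set. An element $\alpha\in\so$ annihilated by $\sum_{k\in J}E_k$ satisfies $\alpha r_k=\lambda_k\,\omega r_k$ on the basis, for some numbers $\lambda_k$. Skew-symmetry gives
$$(\lambda_k-\lambda_l)\<\omega r_k,r_l\>=0.$$
Hence all these $\lambda_k$ are equal, except possibly when $\rho=2$ and $\omega$ lies on a wall. Outside this exceptional case, such elements $\alpha$ form a space of dimension at most $1+d-\nu(\rho)$, so $\dim\sum_{k\in J}E_k\geq\nu(\rho)-1$. If $\rho\leq n-2$, this exceeds $|J|$ by (A) and (\ref{excess}). If $\rho\geq n-1$, it equals $d-1$. In the exceptional case the dimension is at least $\nu(2)-2=2n-5\geq3\geq|J|$. This proves (\ref{hall}) and the claim about strictness.

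By Rado's theorem the multilinear form $p_0(\eta):=\det(\eta_1,\dots,\eta_{d-1})$ is not zero, so it takes both signs. It is the part of top degree of $p$. Hence $\{p>0\}$ is nonempty.

\smallskip

Now let $\omega$ lie on no wall. We claim that $p_0$ is irreducible. In a factorization of a multilinear form, each vector variable occurs in only one factor. Suppose that $\eta_k$ and $\eta_l$ occur in different factors. By the strict form of (\ref{hall}), Rado's condition still holds when $E_l$ is replaced by a second copy of $E_k$, and also when $E_k$ is replaced by a second copy of $E_l$. So for generic $\eta$, $u\in E_k$ and $u'\in E_l$, the vectors $\eta_1,\dots,\eta_{d-1}$ form a basis in which the coordinates $u_l$ and $u'_k$ are both nonzero. Replacing $\eta_k$ by $\eta_k+xu$ and $\eta_l$ by $\eta_l+yu'$ multiplies $p_0(\eta)$ by
$$(1+xu_k)(1+yu'_l)-xy\,u_lu'_k.$$
This is not the product of a function of $x$ and a function of $y$, and the claim follows.

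Write $p=\<c,\eta_{d-1}\>+c'$, where the vector $c$ and the scalar $c'$ are polynomial in $\eta_1,\dots,\eta_{d-2}$. The components of $c$ have no nonconstant common factor, since its part of top degree would be a proper factor of $p_0$. Therefore the algebraic set $\{c=0\}$ has codimension at least two, and its complement is connected. Over this complement, $\{p>0\}$ is a bundle of open half-spaces. This bundle is connected and is dense in $\{p>0\}$, which completes the proof. \fin

\section{Cancelling two zeros (proof of Theorem \ref{cancel})}\label{seccancel}

Write $F=(Y,\Phi)$, where $Y=(F_1,\dots,F_{d-1})$ and $\Phi=F_d$. We shall first arrange that the two zeros lie on a common arc of $\{Y=0\}$, and then make $\Phi$ negative along this arc. The function $h$ will be modified several times without changing its name. It remains regular, with the same value of $N$, until the last step.

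\medskip

\noindent\textit{Step 1: preparation of the two zeros.} By small perturbations, under which we follow the zeros $Q_0$ and $Q_1$, we may assume that:
\begin{itemize}
\item[(i)] $0$ is a regular value of $Y$, so that $\Gamma:=\{Y=0\}$ is a compact curve;
\item[(ii)] $Q_0R\cap Q_1R=\emptyset$;
\item[(iii)] at both $Q_0$ and $Q_1$, a vector $\kappa\in\so$ spanning the tangent line of $\Gamma$ satisfies $\kappa r\neq0$ for all $r\in R$.
\end{itemize}
These are open conditions. The first follows from Sard's theorem and the second from Lemma \ref{key}(b). For the third, we change the gradient of $h$ at the points $Q_ir_k$, $k\leq d-1$, keeping fixed all values, and the gradients at the other pairs, on $Q_0R\cup Q_1R$. Take for $\kappa$ the vector of maximal minors of $dY(Q_i)$, which is polynomial in these changes. Choose $\omega$ on no wall and, by Lemma \ref{det}, independent forms $\eta_k\in E_k(\omega)$. The part of degree $d-1$ of $\kappa$, evaluated at $\eta$, is a nonzero multiple of $\omega$. So none of the polynomial maps $\kappa r$ vanishes identically, and a small generic change gives (iii).

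\medskip

\noindent\textit{Step 2: the path.} Since $Q_0$ and $Q_1$ are nondegenerate, $\Phi$ has nonzero derivative along $\Gamma$ at these points. Choose a smooth path $\gamma_0:I\to O(n)$ as follows. On $[-3,-1]$ it runs along a short arc of $\Gamma$, with $\gamma_0(-2)=Q_0$ and $(\Phi\circ\gamma_0)'>0$. On $[1,3]$ it runs along a short arc of $\Gamma$, with $\gamma_0(2)=Q_1$ and $(\Phi\circ\gamma_0)'<0$. On $[-1,1]$ it avoids the closed set $\{Y=0,\ \Phi\leq0\}$. This is possible because that set is contained in a curve and $d\geq6$. By (ii) and (iii), if the two arcs are short enough, then $(t,r)\mapsto\gamma_0(t)r$ is an embedding of $\{1\leq|t|\leq3\}\times R$.

Let $\gamma$ be a generic path which is $C^\infty$-close to $\gamma_0$ (Lemma \ref{generic}). For $k\leq d-1$, the functions $F_k\circ\gamma$ are $C^\infty$-small on $|t|\geq1$. By the embedding property, there is a $C^1$-small smooth odd function which, for $|t|\geq1$, takes the value $-F_k(\gamma(t))$ at $\gamma(t)r_k$ for $k\leq d-1$, and vanishes at $\gamma(t)r_d$ and at all $\gamma(t)b_i$. After adding it to $h$, we have:
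\begin{itemize}
\item[(P1)] for $|t|\geq1$, $Y(\gamma(t))=0$ and $dY(\gamma(t))$ has rank $d-1$;
\item[(P2)] on $|t|\geq1$, the function $\Phi\circ\gamma$ vanishes only at two points $t_\pm$ close to $\pm2$; it is positive for $1\leq|t|\leq3/2$ and negative at $t=\pm3$;
\item[(P3)] $\gamma([-1,1])$ misses $\{Y=0,\ \Phi\leq0\}$.
\end{itemize}
The path $\gamma$ is now fixed. The zeros $\gamma(t_\pm)$ have opposite indices, and by (G2) they lie in different $G$-orbits.

Orient $\so/\R\omega(t)$ by means of $\omega(t)$ and the orientation of $\so$. For $|t|\geq1$, let $\Delta(t)$ be the determinant of $dY(\gamma(t))$ on this quotient. Up to a fixed sign, the index of $\gamma(t_\pm)$ is the sign of $\Delta\cdot(\Phi\circ\gamma)'$ at $t_\pm$. The two indices are opposite, and so are the signs of the two derivatives. Hence $\Delta$ has the same sign on $[-3,-1]$ and on $[1,3]$. Reversing the orientation if necessary, we take it to be positive.

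\medskip

\noindent\textit{Step 3: deformations which preserve the zeros.} Let $1\leq k\leq d$. Fix tubular coordinates $(t,y)$, $y\in\R^{n-2}$, around the arc $\gamma([-2,2])r_k$. Let $\beta:I\to\R$ and $\zeta:I\to\R^{n-2}$ be smooth functions which vanish for $|t|\geq1$, and put
$$\psi(t,y):=\chi(y/\delta)\big(\beta(t)+\<\zeta(t),y\>\big).$$
Here $\chi\geq0$ is a cutoff function equal to $1$ near $0$. We extend $\psi$ by oddness to the antipodal tube, and by zero elsewhere. By \emph{deforming $h$ along $r_k$} we mean applying Lemma \ref{key}(a) with $a=r_k$ and then adding $\psi$, with $\delta$ small. The first operation changes neither $N$ nor the values of $F$ and $dF$ along $\gamma$. Along $\gamma$, the second one changes only $F_k$ and $dF_k$, only for $|t|<1$, and by amounts which do not depend on $\delta$.

We claim that such a deformation preserves regularity and $N$ in each of the following two cases:
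\begin{itemize}
\item[(a)] $k=d$, $\beta\geq0$, $\zeta=0$, and (P3) holds;
\item[(b)] $k<d$, and $\Phi\circ\gamma>0$ on $[-1,1]$.
\end{itemize}
After applying Lemma \ref{key}(a), choose small open neighborhoods $U_0$ of $\gamma([-3/2,3/2])$ and $U_1$ of $\gamma(\{|t|\geq3/2\})$. By (P2) we may assume that $U_0$ misses $\{Y=0,\ \Phi\leq0\}$ in case (a), and that $\Phi>0$ on $U_0$ in case (b). By (G2), if $U_0$, $U_1$ and $\delta$ are small, then adding $\psi$ does not change $F$ on $U_1$, and on $U_0$ it only adds $\psi(Qr_k)$ to $F_k(Q)$. Moreover, $Qr_k$ is not in the antipodal tube when $Q\in U_0$. Thus, on $U_0$, in case (a) the map $Y$ is unchanged and $\Phi$ does not decrease, while in case (b) the function $\Phi$ is unchanged. In both cases $U_0$ contains no zero, before or after the addition of $\psi$. Lemma \ref{tube}, with $U=U_0\cup U_1$ and $\delta$ small enough, takes care of the zeros outside $UG$. This proves the claim.

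\medskip

\noindent\textit{Step 4: putting the path in $\{Y=0\}$.} We first deform $h$ along $r_d$ as in case (a), choosing $\beta$ so that $\Phi\circ\gamma$ becomes positive on $[-1,1]$.

Next we deform $h$ successively along $r_1,\dots,r_{d-1}$ as in case (b), with $\beta_k:=-F_k\circ\gamma$. By (P1) these functions vanish for $|t|\geq1$. Afterwards $Y\circ\gamma=0$ on $I$, and
$$dF_k(\gamma(t))=a_k(t)+\eta_k(t)\in(\so/\R\omega(t))^*,\qquad 1\leq k\leq d-1.$$
Here $a_k(t)$ is the differential obtained with $\zeta_k=0$, and it does not depend on the deformations along the other $r_l$. The term $\eta_k$ comes from $\zeta_k$. It can be any smooth section of $E_k(\omega(t))$ which vanishes for $|t|\geq1$.

We choose the $\eta_k$ in advance so that $\det(a_k(t)+\eta_k(t))_{k}>0$ for all $t$. To see that this is possible, trivialize the bundle $\bigoplus_kE_k(\omega(t))$ over $[-1,1]$, and let ${\cal O}$ be the open subset where the determinant is positive. By (G1) and Lemma \ref{det}, all fibers of ${\cal O}$ are nonempty, and all but finitely many are connected. Since $\Delta(\pm1)>0$, the zero section lies in ${\cal O}$ near both endpoints. Cover $[-1,1]$ by a finite chain of overlapping intervals on each of which ${\cal O}$ has a constant section, the first and the last being zero. In each overlap pick a time at which the fiber is connected, and join the two sections by a smooth path in that fiber. By compactness this path lies in all nearby fibers. Running through it in a short time interval, we pass from one section to the next inside ${\cal O}$. This gives the required $\eta$.

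At the end of this step, $Y$ vanishes and is a submersion along the whole of $\gamma$. The only zeros of $\Phi\circ\gamma$ are $t_\pm$, and $\Phi(\gamma(\pm3))<0$.

\medskip

\noindent\textit{Step 5: cancellation.} Apply Lemma \ref{key}(a) once more, with $a=r_d$. This preserves the properties just listed. By the implicit function theorem, a small open neighborhood $U$ of $\gamma(I)$ meets $\{Y=0\}$ only in $\gamma(I)$ and in two short prolongations of this arc, on which $\Phi<0$. So the only zeros of $F$ in $U$ are $\gamma(t_\pm)$.

Let $\psi\geq0$ be a smooth function supported in a thin neighborhood of $C_{r_d}$, with $\psi>\max_I\Phi\circ\gamma$ on $C_{r_d}$, and put
$$\tilde h(u):=h(u)-\psi(u)+\psi(-u).$$
By (G2), if $U$ and the support of $\psi$ are small enough, then
$$F^{\tilde h}(Q)=\big(Y(Q),\ \Phi(Q)-\psi(Qr_d)\big)\qquad\mbox{for } Q\in U.$$
The last component is negative on $U\cap\{Y=0\}$. Hence $F^{\tilde h}$ has no zero in $U$, and therefore none in $UG$. By Lemma \ref{tube}, if the support of $\psi$ is thin enough, the zeros outside $UG$ are unchanged and remain nondegenerate. Thus $\tilde h$ is regular and $N(\tilde h)=N(h)-2$, which proves Theorem \ref{cancel}.

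\section{The parity of the number of zeros (proof of Theorem \ref{parity})}\label{secparity}

Let $H$ be a subgroup of $G$, and let $z\in O(n)\setminus H$ be an involution which commutes with $H$. The action of $H$ on $W$ extends to $H\times\{{\rm Id},z\}$, with $z$ acting trivially. The bundle over $O(n)/H$ is therefore a pullback under the double covering
$$O(n)/H\longrightarrow O(n)/(H\times\{{\rm Id},z\}).$$
Pulling back a transverse section, we obtain a transverse section whose zeros come in pairs exchanged by $z$.

If $G=\{\pm{\rm Id}\}$, take $H=G$ and $z={\rm diag}(-1,-1,1,\dots,1)$. Since $z$ preserves each component of $O(n)/G$, we get $e(R)=0$.

Now let $R=A_n$, realized as the set of vectors $(e_i-e_j)/\sqrt2$ in the hyperplane $\sum x_i=0$ of $\R^{n+1}$. Here $G=S_{n+1}\times\{\pm{\rm Id}\}$, and $O(n)/G$ is connected. Take $H=H_0\times\{\pm{\rm Id}\}$, where $H_0$ is a Sylow $2$-subgroup of $S_{n+1}$. The covering $O(n)/H\to O(n)/G$ has odd degree, so it suffices to find $z$ as above.

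The group $H_0$ preserves a partition of the $n+1$ indices into two nonempty sets, possibly exchanging them. Indeed, if $H_0$ is not transitive, take an orbit and its complement. If it is transitive, take the two orbits of a subgroup of index two which contains the stabilizer of a point. Let $v\neq0$ be a vector of the hyperplane whose coordinates are constant on each of the two sets, and let $z$ be the reflection in $v^\perp$. Since $H$ preserves the line $\R v$, it commutes with $z$.

It remains to check that neither $z$ nor $-z$ is a permutation. A permutation with $f$ fixed points has trace $f-1$ on the hyperplane. The trace of $-z$ is $2-n\leq-2$, so $-z$ is not a permutation. The trace of $z$ is $n-2$, so $z$ could only be a transposition. Then $v$ would be a multiple of some $e_i-e_j$, whose coordinates take three distinct values, a contradiction. Hence $z\notin H$, and $e(A_n)=0$.

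\end{document}
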